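\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs,fullpage,hyperref}
\usepackage[parfill]{parskip}

\title{Minimal Idempotents on Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\D}{\mathscr{D}}
\newcommand{\DG}{\D_G(G)}
\newcommand{\DGp}{\D_{G'}(G')}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\Ru}{\mathscr{R}_u}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\kk}{\mathtt{k}}
\newcommand{\Gaff}{G_{\mathrm{aff}}}
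\newcommand{\av}{\operatorname{av}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\xto}{\xrightarrow}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an algebraic group over an algebraically closed field of characteristic $p>0$, and let $\DG$ be the braided monoidal category of conjugation equivariant $\Ql$-complexes on $G$. Drinfeld conjectured that for affine $G$ the minimal idempotents of $\DG$ are exactly the idempotents induced from admissible pairs, that they are locally closed, and that induction identifies the corresponding Hecke subcategories. This was proved by Boyarchenko and Drinfeld for unipotent groups, and by Deshpande for groups with solvable neutral component. In this paper we prove the conjecture for every algebraic group, connected or not, affine or not, and for every $p$. In particular, on a reductive group the only idempotents are $0$ and the unit object. We also determine when two admissible pairs give the same idempotent, and we show that $\DG$ has no nonzero nilpotent objects.
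\end{abstract}

\tableofcontents

\section{Introduction}
The irreducible characters of a finite group are, up to scalars, the minimal idempotents in its convolution algebra of class functions. Boyarchenko and Drinfeld \cite{BD} based their theory of character sheaves on a unipotent group $G$ on a geometric form of this fact. They showed that each minimal idempotent in $\DG$ is induced from a datum called an admissible pair, and they found the character sheaves inside the Hecke subcategories of these idempotents. Drinfeld conjectured that minimal idempotents have the same description on any affine group. The conjecture is formulated in Deshpande's paper \cite{De1}, where it is proved for groups with solvable neutral component. On this basis Deshpande \cite{De2} developed character sheaves on such groups. For reductive groups, where character sheaves were defined by Lusztig \cite{Lu}, the conjecture says that $\DG$ has no idempotents besides $0$ and the unit. This case is stated as an open question in \cite[\S9]{De1}, and to our knowledge it has remained open. The present paper proves the whole conjecture.

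\subsection{Notation and conventions}
We work over an algebraically closed field $\kk$ of characteristic $p>0$. We fix a prime $\ell\neq p$ and a trivialization of the Tate twist. As in \cite[\S1.9]{BD}, we pass to perfectizations, which does not affect \'etale sheaves. Thus a \emph{variety} is the perfectization of a separated $\kk$-scheme of finite type, and an \emph{algebraic group} is the perfectization of a smooth group scheme of finite type, \emph{not necessarily affine}. Terms such as smooth, proper and tangent space refer to models of finite type. Subgroups are closed.

We write $\Gaff$ for the largest connected affine subgroup of $G$. It is normal, and $G/\Gaff$ is proper by Chevalley's theorem. The unipotent radical $\Ru(G)$ is that of $\Gaff$. Our commutators are $[x,y]=xyx^{-1}y^{-1}$.

Put $\D(X)=D^b_c(X,\Ql)$. All functors are derived, and complexes on a closed subvariety are extended by zero without comment. If $\mu$ is the multiplication of $G$, we have two convolutions on $\D(G)$,
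\[
M\ast N=\mu_!(M\boxtimes N),\qquad M\star N=\mu_*(M\boxtimes N).
\]
The monoidal structure is always $\ast$, with unit $\delta_1$. We often write pullbacks using variables. For example, $M(zy^{-1})$ is the pullback of $M$ along $(z,y)\mapsto zy^{-1}$. Formulas in this notation are isomorphisms of complexes, and not only of stalks. We freely use smooth and proper base change, the projection formula, and the K\"unneth formula $M\boxtimes h_*N\xto{\cong}(\id\times h)_*(M\boxtimes N)$ of \cite[4.2.7]{BBD}.

\subsection{Main goal}
By \cite{De1}, the main task is to prove that the so-called Heisenberg idempotents are minimal. Let us describe the argument for a connected reductive group $G$ with Borel subgroup $B$. Let $f\in\DG$ be an idempotent. The difficulty is that we are only given an abstract isomorphism $f\ast f\cong f$, and no morphism relating $f$ to $\delta_1$.

We let $f$ act on complexes which transform by a multiplicative local system under right translation by $B$. Because $G/B$ is proper and $f$ is central, this functor commutes with its right adjoint. The unit and counit of the adjunction then supply the missing morphisms. They force the horocycle transform of $f$ to be supported on $B$, where Deshpande's theorem on tori applies. Finally we recover $f$ from its horocycle transform. In the general Heisenberg case $B$ is replaced by a smaller subgroup $S$, which we call a polarization. Then $G/S$ is not proper, and the Fourier--Deligne transform makes up for this.

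Two of the steps have familiar models. Theorem \ref{exchange} is modelled on the rigidity of finite Hecke categories (see \cite{BN}, \cite{E}). Proposition \ref{summand} extends the classical fact that $\delta_1$ is a summand of the Springer sheaf, whose use for the horocycle transform goes back to \cite{MV} (see also \cite[\S3.2]{BITV}). The passage from Heisenberg idempotents to arbitrary ones in \S\ref{s:ind} follows \cite{BD} and \cite{De1}.

\section{Definitions and main results}

\subsection{Equivariant derived categories and averaging}\label{s:av}
For a group $K$ acting on $X$, let $\D_K(X)$ be the bounded constructible derived category of the stack $[X/K]$. Subgroups of $G$ act on $G$ by conjugation. For $K'\subset K\subset G$, the averaging functor $\av_{K/K'}:\D_{K'}(G)\to\D_K(G)$ is the $!$-pushforward along $[G/K']\to[G/K]$. It integrates the conjugates ${}^gM$ over $gK'\in K/K'$. Averaging is transitive, and base change and the projection formula give
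\begin{equation}\label{proj}
N\ast\av_{K/K'}M\cong\av_{K/K'}(N\ast M),\qquad (\av_{K/K'}M)\ast N\cong\av_{K/K'}(M\ast N)
\end{equation}
for $N\in\D_K(G)$. Induction $\ind_{G'}^G:\DGp\to\DG$ is extension by zero followed by $\av_{G/G'}$.

For $N\in\DG$, the automorphism $(x,y)\mapsto(y,y^{-1}xy)$ of $G\times G$ gives isomorphisms
\begin{equation}\label{central}
N\ast M\cong M\ast N,\qquad N\star M\cong M\star N,
\end{equation}
natural in $M\in\D(G)$. If $K$ is connected, the forgetful functor is fully faithful on $K$-equivariant sheaves. Hence two objects of $\D_K(X)$ are isomorphic if their underlying complexes are isomorphic and concentrated in one degree.

\subsection{Idempotents in monoidal categories}\label{s:idem}
Let $(\M,\ast,\mathbf 1)$ be a triangulated braided monoidal category. An object $f$ is an \emph{idempotent} if $f\ast f\cong f$, and is \emph{nilpotent} if $f^{\ast n}=0$ for some $n\geq1$. The \emph{Hecke subcategory} $f\M$ of an idempotent consists of the $M$ with $f\ast M\cong M$. A nonzero idempotent $f$ is \emph{minimal} if $f\ast f'$ is isomorphic to $0$ or $f$ for every idempotent $f'$. Equivalently, $0$ and $f$ are the only idempotents in $f\M$.

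An idempotent $f$ is \emph{closed} (resp.\ \emph{open}) if some arrow $\mathbf 1\to f$ (resp.\ $f\to\mathbf 1$) becomes invertible after convolution with $f$. It is \emph{locally closed} if it is an open idempotent in the Hecke subcategory of a closed one. Triangulated monoidal functors preserve these notions. If $f$ is locally closed, then $f\M$ is a triangulated monoidal category with unit $f$, and its locally closed idempotents are locally closed in $\M$ (\cite[Thm.~2.6, Cor.~2.8]{De1}).

\subsection{Serre duality and admissible pairs}
A rank one local system $\cL$ on a connected group is \emph{multiplicative} if $\cL(xy)\cong\cL(x)\otimes\cL(y)$. If $\Lambda$ is connected, commutative and unipotent, its multiplicative local systems are parametrized by the Serre dual $\Lambda^*$, with a universal local system $\sU_\Lambda$ on $\Lambda^*\times\Lambda$ which is multiplicative in each variable. The functor $\Lambda\mapsto\Lambda^*$ is an exact, dimension preserving duality on such groups (see \cite[Appendix A]{B}).

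A \emph{pair} $(H,\cL)$ for $G$ is a connected unipotent subgroup $H$ with a multiplicative local system $\cL$. It is \emph{normal} if $H$ is normal in $G$. Its \emph{normalizer} $G'$ is the stabilizer of the isomorphism class of $\cL$ in $N_G(H)$. The local system $\cL$ has a canonical $G'$-equivariant structure, trivial over $1\in H$, and
\[
e_\cL:=\cL[2\dim H]\in\DGp
\]
is a closed idempotent (\cite[Prop.~8.1(a)]{B}). We write $(H_1,\cL_1)\leq(H_2,\cL_2)$ if $H_1\subset H_2$ and $\cL_2|_{H_1}\cong\cL_1$. In that case $e_{\cL_1}\ast e_{\cL_2}\cong e_{\cL_2}\cong e_{\cL_2}\ast e_{\cL_1}$. A pair is \emph{compatible} with $M\in\D(G)$ if $e_\cL\ast M\neq0$. Two pairs are \emph{compatible} if $e_{\cL_1}\ast e_{\cL_2}\neq0$, or equivalently if $\cL_1$ and $\cL_2$ are isomorphic on $(H_1\cap H_2)^\circ$.

\begin{defn}[{\cite[\S2.6]{De1}}]
Let $(H,\cL)$ be a pair with normalizer $G'$ and put $V=\Ru(G')/H$. The pair is \emph{admissible} if:
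\begin{itemize}
\item[(i)] $V$ is commutative;
\item[(ii)] the homomorphism $\phi_\cL:V\to V^*$ characterized by $\cL([u,v])\cong\sU_V(\phi_\cL(\bar u),\bar v)$ is an isogeny;
\item[(iii)] (Mackey condition) for $g\notin G'$, the pairs $(H,\cL)$ and $({}^gH,{}^g\cL)$ are not compatible.
\end{itemize}
If moreover $G'=G$, the pair and the idempotent $e_\cL$ are called \emph{Heisenberg}.
\end{defn}

An admissible pair is thus a Heisenberg pair for its normalizer. For any pair satisfying (iii) we put $f_\cL:=\ind_{G'}^Ge_\cL$. This is an idempotent (see Proposition \ref{mackey}).

\subsection{The main conjecture}
The following is stated for affine $G$ in \cite[Conj.~2.22]{De1}.

\begin{conj}[Drinfeld]\label{conj}
\leavevmode
\begin{itemize}
\item[(i)] For every admissible pair $(H,\cL)$, the idempotent $f_\cL$ is locally closed, and $\ind_{G'}^G:e_\cL\DGp\to f_\cL\DG$ is an equivalence of braided monoidal categories.
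\item[(ii)] For every admissible pair, $f_\cL$ is minimal.
\item[(iii)] Every minimal idempotent of $\DG$ is isomorphic to $f_\cL$ for some admissible pair.
\end{itemize}
\end{conj}

\subsection{Main results}
In the following statements $G$ is an arbitrary algebraic group over $\kk$. After the preparations of \S\S\ref{s:pol}--\ref{s:spr}, we prove in \S\ref{s:heis}:

\begin{thm}\label{main1}
Let $e\in\DG$ be a Heisenberg idempotent. Then $e$ is minimal, and $e\DG$ has no nonzero nilpotent objects.
\end{thm}

Taking the trivial pair answers the question from \cite[\S9]{De1} mentioned above.

\begin{cor}
If $\Ru(G)=1$, for example if $G$ is a possibly disconnected reductive group, then every idempotent in $\DG$ is isomorphic to $0$ or $\delta_1$.
\end{cor}

In \S\ref{s:ind} we deduce:

\begin{thm}\label{main2}
Conjecture \ref{conj} holds for every algebraic group $G$.
\end{thm}

For affine groups this follows at once from Theorem \ref{main1} and \cite[Thm.~2.29]{De1}. We give the reduction in full in order to cover non-affine groups and to obtain the following complements.

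\begin{thm}\label{main3}
\leavevmode
\begin{itemize}
\item[(i)] Two admissible pairs give isomorphic idempotents in $\DG$ if and only if the first is compatible with some $G$-conjugate of the second.
\item[(ii)] For every nonzero $M\in\DG$ there is a minimal idempotent $f$ with $f\ast M\neq0$.
\item[(iii)] The category $\DG$ has no nonzero nilpotent objects.
\end{itemize}
\end{thm}

\section{Polarizations of Heisenberg admissible pairs}\label{s:pol}
In \S\S\ref{s:pol}--\ref{s:heis}, $(H,\cL)$ is a Heisenberg admissible pair for $G$. We put $U=\Ru(G)$ and $e=e_\cL$.

\subsection{Polarizations}\label{s:poldef}
Let $L$ be a connected subgroup with $H\subset L\subset U$, and suppose that $\cL$ extends to a multiplicative local system on $L$. Then $\cL([u,v])$ is trivial on $L\times L$. So the composite of the surjections $U/H\to(U/H)^*\to(L/H)^*$ factors through a surjection
\begin{equation}\label{psi}
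\psi:U/L\to(L/H)^*,\qquad\text{with}\quad \cL([u,v])\cong\sU_{L/H}(\psi(\bar u),\bar v)\ \text{ on }U\times L.
\end{equation}
Hence $\dim L/H\leq\frac12\dim U/H$, and in case of equality $\psi$ is an isogeny.

\begin{defn}
A \emph{polarization} of $(H,\cL)$ is a connected subgroup $S$ with $H\subset S\subset\Gaff$, together with a multiplicative local system $\E$ on $S$ extending $\cL$, such that
\begin{itemize}
\item[(i)] $B:=SU$ is a Borel subgroup of $\Gaff$;
\item[(ii)] $L:=S\cap U$ is connected and $\dim L/H=\frac12\dim U/H$.
\end{itemize}
\end{defn}

Given a polarization, we put $\Omega=U/L$ and identify it with both $B/S$ and $S\backslash B$. Since $\Omega$ is affine and $L$ is connected unipotent, we may fix a section $\sigma:\Omega\to U$ of varieties. The group $S$ is connected solvable. We denote its unipotent radical by $A$, so that $A\cap U=L$. We have the idempotents
\[
e_L:=\E|_L[2\dim L],\qquad e_A:=\E|_A[2\dim A]\qquad\text{in }\D_S(G).
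\]

\subsection{Existence after enlarging the group}
Polarizations need not exist, since $\dim U/H$ can be odd. We get around this by the usual device of adding a copy with the opposite form.

Choose a maximal torus $T\subset\Gaff$ and a cocharacter $\lambda$ of $T$ which pairs nontrivially with every nonzero weight of $T$ on the Lie algebra of $\Gaff$. For a connected unipotent subgroup $J$ normalized by $T$, let $J_0=J^T$, and let $J_\pm$ consist of the elements contracted to $1$ by conjugation with $\lambda(t)^{\pm1}$ as $t\to0$. Let $P\subset\Gaff$ consist of the $g$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists. We use the following standard facts (see \cite[\S2.1]{CGP}).
\begin{itemize}
\item These subgroups are connected, and multiplication $J_-\times J_0\times J_+\to J$ is an isomorphism of varieties.
\item $P\cap J=J_0J_+$, and $PU$ is a Borel subgroup of $\Gaff$.
\item The limit map is a homomorphism from $P$ onto the Cartan subgroup $T\times U_0$.
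\end{itemize}
Let $r:P\to U_0$ be the limit map followed by the projection.

\begin{lem}\label{contract}
The restrictions of $\cL$ to $H_+$ and $H_-$ are trivial.
\end{lem}
\begin{proof}
(Compare \cite[Lem.~A.1]{De1}.) The action of $\mathbb G_m$ on $H_+$ extends to $a:\mathbb A^1\times H_+\to H_+$ with $a(0,h)=1$. By equivariance, the local systems $\cL(a(t,h))$ and $\cL(h)$ are isomorphic over $t\neq0$. As $\mathbb A^1\times H_+$ is normal, they are isomorphic everywhere. Now put $t=0$. The same argument applies to $H_-$.
\end{proof}

\begin{prop}\label{polexists}
Put $G^\sharp=G\times U_0$, $H^\sharp=H\times H_0$ and $\cL^\sharp=\cL\boxtimes(\cL|_{H_0})^{-1}$. Then $(H^\sharp,\cL^\sharp)$ is a Heisenberg admissible pair for $G^\sharp$, and it has a polarization.
\end{prop}
\begin{proof}
The pair is normalized by $G^\sharp$, whose unipotent radical is $U^\sharp=U\times U_0$, and $U^\sharp/H^\sharp$ is commutative. We have $[U_0,U_\pm]\subset H\cap U_\pm=H_\pm$. So by Lemma \ref{contract}, for $u\in U_0$ the multiplicative local system $\phi_\cL(\bar u)$ is trivial on $U_+$ and $U_-$. If it is also trivial on $U_0$, then it is trivial on $U=U_-U_0U_+$. Thus the map $U_0/H_0\to(U_0/H_0)^*$ defined by $\cL|_{H_0}$ has finite kernel, and the pair is Heisenberg admissible.

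Let $P^\sharp=\{(x,r(x)):x\in P\}$ and $S=H^\sharp P^\sharp$. Since $\cL^\sharp$ is equivariant, $\cL^\sharp\boxtimes\Ql$ is multiplicative on $H^\sharp\rtimes P^\sharp$. The kernel of $H^\sharp\rtimes P^\sharp\to S$ consists of the $(y^{-1},y)$ with $y$ in
\[
H^\sharp\cap P^\sharp=\{(hh',h):h\in H_0,\ h'\in H_+\}.
\]
This group is connected, and $\cL^\sharp$ is trivial on it by Lemma \ref{contract}. Therefore $\cL^\sharp\boxtimes\Ql$ descends to a multiplicative local system $\E$ on $S$ extending $\cL^\sharp$.

The group $SU^\sharp=PU\times U_0$ is a Borel subgroup of $\Gaff\times U_0$. The group
\[
L=S\cap U^\sharp=H^\sharp\cdot\{(uu',u):u\in U_0,\ u'\in U_+\}
\]
is connected, and $\dim L/H^\sharp=d_+$, where $d_\pm:=\dim U_0/H_0+\dim U_\pm/H_\pm$. By \S\ref{s:poldef} we have $d_+\leq\frac12\dim U^\sharp/H^\sharp$. Replacing $\lambda$ by $\lambda^{-1}$ gives the same bound for $d_-$. Since $d_++d_-=\dim U^\sharp/H^\sharp$, both bounds are equalities.
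\end{proof}

\section{Convolution with and without supports}\label{s:conv}
Fix a polarization $(S,\E)$ of $(H,\cL)$. Let $\A_\E\subset\D(G)$ be the full subcategory of those $M$ for which there exists an isomorphism
\begin{equation}\label{quasi}
M(gs)\cong M(g)\otimes\E(s)\quad\text{on }G\times S.
\end{equation}
It contains $\E$. By base change and the K\"unneth formula, it is stable under $X\ast(\cdot)$ and $X\star(\cdot)$ for every $X\in\D(G)$.

\subsection{An exchange isomorphism}
\begin{thm}\label{exchange}
For $X,Y\in\D(G)$ there is an isomorphism $X\ast(M\star Y)\cong(X\ast M)\star Y$, natural in $M\in\A_\E$.
\end{thm}

To prove this, consider the projections
\[
G\times G\xto{\ q\ }G\times(S\backslash G)\xto{\ \pi\ }G,
\]
and put $\Theta(M)=M(zy^{-1})\otimes Y(y)$, a complex in the variables $(z,y)\in G\times G$. Then $M\star Y=\pi_*q_*\Theta(M)$. On all three spaces we let $X\ast(\cdot)$ denote left convolution in the variable $z$. It commutes with $\Theta$, $q^*$ and $\pi_!$. By adjunction we obtain a natural morphism
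\begin{equation}\label{ex}
X\ast q_*\Theta(M)\longrightarrow q_*(X\ast\Theta(M))\cong q_*\Theta(X\ast M).
\end{equation}

\begin{lem}\label{lemq}
For $M\in\A_\E$, the morphism \eqref{ex} is an isomorphism.
\end{lem}
\begin{proof}
The assertion is \'etale local on $S\backslash G$. So we may replace $S\backslash G$ by an \'etale chart $Q$ over which $G\to S\backslash G$ has a section $\gamma$, and write $y=s\gamma(w)$ with $s\in S$, $w\in Q$. Make the change of variable $z'=z\gamma(w)^{-1}$ on the source and target of $q$. It commutes with left translations. By \eqref{quasi}, $\Theta(M)$ becomes $M\boxtimes Y_1$, where $Y_1=\E^{-1}(s)\otimes Y(s\gamma(w))$. The map $q$ becomes $\id_G\times h$, where $h:S\times Q\to Q$ is the projection. Then \eqref{ex} is identified with the K\"unneth isomorphism
\[
(X\ast M)\boxtimes h_*Y_1\longrightarrow(\id\times h)_*\bigl((X\ast M)\boxtimes Y_1\bigr).\qedhere
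\]
\end{proof}

Call a complex $K$ \emph{clean} for a map $h$ if the canonical morphism $h_!K\to h_*K$ is invertible. Cleanness is preserved by smooth base change, and can be checked after a smooth surjective base change. It is unaffected by tensoring with a rank one local system pulled back from the target.

\begin{lem}\label{lempi}
For $M\in\A_\E$, the complex $K=q_*\Theta(M)$ is clean for $\pi$.
\end{lem}
\begin{proof}
Let $Y'\in\D(G)$ be the $*$-pushforward of $\E^{-1}(s)\otimes Y(sy)$ along the projection $S\times G\to G$. Smooth base change, \eqref{quasi} and the K\"unneth formula in the coordinates $(zy^{-1},y)$ give
\[
K(z,Sy)\cong M(zy^{-1})\otimes Y'(y)\quad\text{on }G\times G.
\]
Since $B\backslash G$ is proper, it is enough to show that $K$ is clean for $G\times(S\backslash G)\to G\times(B\backslash G)$. We make the smooth surjective base change
\[
G\times L\times G\to G\times(B\backslash G),\qquad(x,v,y)\mapsto(xvy,By).
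\]
The fibre product is $G\times L\times G\times\Omega$, and it maps to $G\times(S\backslash G)$ by $(x,v,y,\omega)\mapsto(xvy,Suy)$, where $u=\sigma(\omega)$. We have $xvu^{-1}=xu^{-1}\cdot[u,v]v$ with $[u,v]\in H$ and $v\in L$. So by \eqref{quasi} and \eqref{psi}, the pullback of $K$ is
\[
M(xvu^{-1})\otimes Y'(uy)\cong K_0(x,y,\omega)\otimes\sU_{L/H}(\psi(\omega),\bar v)\otimes\E(v),
\]
where $K_0=M(xu^{-1})\otimes Y'(uy)$ does not involve $v$. We must show that this is clean for the projection which forgets $\omega$.

The factor $\E(v)$ may be dropped. As $\psi$ is finite, we may first push forward along $\psi$. What remains is the base change, along the smooth map $L\to L/H$, of the complex $(\id\times\psi)_*K_0\otimes\sU_{L/H}$ on $G\times G\times(L/H)^*\times L/H$. By Proposition \ref{fourier}, that complex is clean for the projection which forgets $(L/H)^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exchange}]
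For all $M\in\D(G)$ we have natural morphisms
\[
X\ast\pi_*q_*\Theta(M)\longleftarrow X\ast\pi_!q_*\Theta(M)\longrightarrow\pi_!q_*\Theta(X\ast M)\longrightarrow\pi_*q_*\Theta(X\ast M).
\]
Let $M\in\A_\E$. The middle arrow is invertible by Lemma \ref{lemq}. The outer ones are invertible by Lemma \ref{lempi}, applied to $M$ and to $X\ast M$.
\end{proof}

\subsection{Functors which commute with their adjoints}
\begin{lem}\label{abstract}
Let $\A$ be an additive $\Ql$-linear category with finite dimensional Hom spaces. Let $F$ be a linear endofunctor with a right adjoint $R$, and suppose that $FR\cong RF$.
\begin{itemize}
\item[(i)] If $F^nE=0$ for some $n\geq1$, then $FE=0$.
\item[(ii)] If $F^2\cong F$ and $\End(E)=\Ql$, then $FE=0$ or $FE\cong E$.
\end{itemize}
\end{lem}
\begin{proof}
(i) For $n\geq2$, the object $F^{n-1}E$ is a retract of $FRF^{n-1}E\cong RF^nE=0$. Now use induction on $n$.

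(ii) We have $R^2\cong R$ by uniqueness of adjoints. So $\Pi:=RF$ satisfies $\Pi^2\cong\Pi$ and $F\Pi\cong\Pi$. Let $\eta:\id\to\Pi$ be the unit, and let $\varepsilon:\Pi\cong FR\to\id$ be given by the counit. By the triangle identities, $\Pi\eta_E$ and $\eta_{\Pi E}$ are split monomorphisms and $\Pi\varepsilon_E$ is a split epimorphism. Each of them has isomorphic source and target. In a finite dimensional algebra a one-sided inverse is an inverse, so all three are isomorphisms.

Put $u=\eta_E\circ\varepsilon_E\in\End(\Pi E)$. Then $\Pi u$ is invertible. By naturality $\eta_{\Pi E}\circ u=\Pi u\circ\eta_{\Pi E}$, so $u$ is invertible. Hence $\Pi E$ is a retract of $E$. As $\End(E)=\Ql$, either $\Pi E=0$ or $\Pi E\cong E$. In the first case $\End(FE)=\Hom(E,\Pi E)=0$. In the second, $FE\cong F\Pi E\cong\Pi E\cong E$.
\end{proof}

\begin{prop}\label{dichotomy}
Let $(S,\E)$ be a polarization and let $f\in\DG$. If $f$ is an idempotent, then $f\ast\E$ is isomorphic to $0$ or $\E$. If $f$ is nilpotent, then $f\ast\E=0$.
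\end{prop}
\begin{proof}
Let $f^\dagger\in\DG$ be the pullback of the Verdier dual of $f$ along $g\mapsto g^{-1}$. By Verdier duality, the functor $F=f\ast(\cdot)$ on $\D(G)$ has right adjoint $R=f^\dagger\star(\cdot)$. Both preserve $\A_\E$. By \eqref{central} and Theorem \ref{exchange}, we have isomorphisms
\[
FRM\cong f\ast(M\star f^\dagger)\cong(f\ast M)\star f^\dagger\cong RFM,
\]
natural in $M\in\A_\E$. Since $S$ is connected, $\End(\E)=\Ql$. Now apply Lemma \ref{abstract}.
\end{proof}

\section{An analogue of the Springer sheaf}\label{s:spr}
We keep the polarization $(S,\E)$ and define
\[
\Sigma:=\av_{\Gaff/S}(e_A)\in\D_{\Gaff}(G).
\]
As $e\ast e_A\cong e_A$, this object lies in $e\D_{\Gaff}(G)$ by \eqref{proj}. For reductive $G$ it is the Springer sheaf.

\begin{lem}\label{avL}
The object $e$ is a direct summand of $\av_{B/S}(e_L)$ in $\D_B(G)$.
\end{lem}
\begin{proof}
Since $B/S=U/L$ and $L$ is normal in $U$, the complex $\av_{B/S}(e_L)$ is supported on $L$. By \eqref{psi}, its stalk at $v\in L$ is, up to a shift, the compactly supported cohomology of the multiplicative local system $\sU_{L/H}(-\psi(\omega),\bar v)$ on $\Omega$. This vanishes unless the local system is trivial, that is, unless $\bar v$ lies in the finite kernel of the isogeny dual to $\psi$.

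So the support is a finite union of cosets of $H$, and the restriction to the $B$-stable coset $H$ is a direct summand. As $\cL$ is $B$-equivariant and $\Omega$ is an affine space, this restriction is $\cL[2\dim L-2\dim\Omega]=\cL[2\dim H]=e$.
\end{proof}

\begin{prop}\label{summand}
The object $e$ is a direct summand of $\Sigma$ in $\D_{\Gaff}(G)$.
\end{prop}
\begin{proof}
Let $\mathcal B=\Gaff/B$ be the flag variety, $\nu$ its dimension, and $W$ the Weyl group of $\Gaff/U$. The unipotent radical of $B/U$ is $\bar A=A/L$, and it has dimension $\nu$. In $\D_B(\bar A)$ we have the Gysin and restriction morphisms
\[
\delta_1\longrightarrow\Ql[2\nu]\longrightarrow\delta_1[2\nu].
\]
By the self-intersection formula, their composite is multiplication by the equivariant Euler class $c\in H^{2\nu}_B(\mathrm{pt})$ of the tangent space $T_1\bar A$. Pull back along $A\to\bar A$ and tensor with $\E|_A[2\dim L]$. We get morphisms $e_L\to e_A\to e_L[2\nu]$ in $\D_S(G)$ whose composite is multiplication by $c$.

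Multiplication by $c$ is a natural transformation, and it commutes with $\av_{B/S}$ by the projection formula. Hence, by Lemma \ref{avL}, the morphism $c:e\to e[2\nu]$ in $\D_B(G)$ factors through $\av_{B/S}(e_A)$. Now apply $\av_{\Gaff/B}$. We have $\av_{\Gaff/B}(e)\cong e\otimes R\Gamma(\mathcal B)$, with $R\Gamma(\mathcal B)\in\D_{\Gaff}(\mathrm{pt})$. So the middle arrow of
\[
e\xto{\ \mathrm{unit}\ }e\otimes R\Gamma(\mathcal B)\xto{\ c\ }e\otimes R\Gamma(\mathcal B)[2\nu]\xto{\ \mathrm{trace}\ }e
\]
factors through $\Sigma$. The composite is the scalar $\int_{\mathcal B}c$. The weights of $T_1\bar A$ are the negatives of the weights of the tangent space of $\mathcal B$ at its base point. Therefore
\[
\int_{\mathcal B}c=(-1)^\nu\int_{\mathcal B}c_\nu(T\mathcal B)=(-1)^\nu\chi(\mathcal B)=(-1)^\nu|W|\neq0.
\]
Thus $e$ is a retract of $\Sigma$.
\end{proof}

\begin{cor}\label{conservative}
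If $M\in e\D_{\Gaff}(G)$ and $M\ast e_A=0$, then $M=0$.
\end{cor}
\begin{proof}
The object $M\cong M\ast e$ is a summand of $M\ast\Sigma\cong\av_{\Gaff/S}(M\ast e_A)$.
\end{proof}

\section{Analysis of Heisenberg idempotents}\label{s:heis}

\subsection{Reduction to a torus}
We need two known results about a torus $T$. For a continuous character $\chi$ of the tame fundamental group of $T$, with values in $\Ql^\times$, let $\mathcal K_\chi$ be the corresponding Kummer local system. It is multiplicative.

\begin{thm}\label{torus}
\leavevmode
\begin{itemize}
\item[(i)] {\rm(Laumon; see \cite[Prop.~3.4.5]{GL}.)} If $M\in\D(T)$ and $R\Gamma_c(T,M\otimes\mathcal K_\chi)=0$ for all $\chi$, then $M=0$.
\item[(ii)] {\rm(\cite[Prop.~7.1]{De1}.)} Every idempotent in $\D(T)$ is isomorphic to $0$ or $\delta_1$.
\end{itemize}
\end{thm}

\begin{prop}\label{horocycle}
Let $(S,\E)$ be a polarization and let $f\in\DG$. If $f$ is an idempotent, then $f\ast e_A$ is isomorphic to $0$ or $e_A$ in $\D_S(G)$. If $f$ is nilpotent, then $f\ast e_A=0$.
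\end{prop}
\begin{proof}
Write $S=A\rtimes T$ with $T$ a torus, and let $\tau:S\to T$ be the projection. Put $M=f\ast e_A$ and $\E_\chi=\E\otimes\tau^*\mathcal K_\chi$. Each $(S,\E_\chi)$ is again a polarization, and $e_A\ast(\E_\chi|_T)\cong\E_\chi[2\dim A]$. So for every $g\in G$,
\[
R\Gamma_c\bigl(T,\,M(gt^{-1})\otimes\E(t)\otimes\mathcal K_\chi(t)\bigr)\cong(f\ast\E_\chi)_g[2\dim A].
\]
By Theorem \ref{torus}(i), $M_g=0$ whenever the right side vanishes for all $\chi$. Proposition \ref{dichotomy} now shows that $M=0$ if $f$ is nilpotent, and that $M$ is supported on $S$ if $f$ is an idempotent.

In the latter case $M$ is an idempotent of $\D(S)$ by \eqref{central}. The functor $\Psi:\D(S)\to\D(T)$ given by $\Psi(N)=\tau_!(N\otimes\E^{-1})$ is monoidal. Hence $\Psi(M)$ is $0$ or $\delta_1$ by Theorem \ref{torus}(ii). On the other hand, base change gives
\[
M\cong M\ast e_A\cong\E\otimes\tau^*\Psi(M)[2\dim A].
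\]
So the complex underlying $M$ is $0$ or $e_A$. As $S$ is connected, the same holds in $\D_S(G)$ by \S\ref{s:av}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
First we reduce to the case where a polarization exists. In the notation of Proposition \ref{polexists}, $e_{\cL^\sharp}=e\boxtimes e'$ with $e'=(\cL|_{H_0})^{-1}[2\dim H_0]$. If $f\in e\DG$ is an idempotent or is nilpotent, then the same is true of $f\boxtimes e'\in e_{\cL^\sharp}\D_{G^\sharp}(G^\sharp)$. We recover $f\in\DG$ from $f\boxtimes e'$ by restricting to $G\times\{1\}$ and shifting. So it suffices to treat $G^\sharp$, and we may assume that $(H,\cL)$ has a polarization $(S,\E)$.

Let $f\in e\DG$ be nonzero. Then $f\ast e_A\neq0$ by Corollary \ref{conservative}, so $f$ is not nilpotent by Proposition \ref{horocycle}. Suppose now that $f$ is an idempotent. The same proposition gives $f\ast e_A\cong e_A$ in $\D_S(G)$. By \eqref{proj},
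\[
f\ast\Sigma\cong\Sigma\quad\text{in }\D_{\Gaff}(G).
\]
This category has finite dimensional Hom spaces, and it is Karoubian because it has a bounded $t$-structure \cite{LC}. So the Krull--Schmidt theorem holds in it. Write $\Sigma=\Sigma_1\oplus\dots\oplus\Sigma_n$ with each $\Sigma_i$ indecomposable. As $e$ is a closed idempotent, each $\Sigma_i$ lies in $e\D_{\Gaff}(G)$. By \eqref{central} and Corollary \ref{conservative}, the underlying complexes satisfy
\[
f\ast\Sigma_i\ast e_A\cong\Sigma_i\ast f\ast e_A\cong\Sigma_i\ast e_A\neq0.
\]
Thus $\Sigma\cong\bigoplus_if\ast\Sigma_i$ is a decomposition into $n$ nonzero summands. These must be the indecomposable summands of $\Sigma$ in some order. The object $e$ is indecomposable, so by Proposition \ref{summand} we have $e\cong f\ast\Sigma_i$ for some $i$. Hence
\[
f\cong f\ast e\cong f\ast f\ast\Sigma_i\cong f\ast\Sigma_i\cong e\quad\text{in }\D_{\Gaff}(G).
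\]

It remains to compare the $G$-equivariant structures. Two such structures on a rank one local system on the connected variety $H$ differ by a character $\xi$ of $\pi_0(G)$. So $f\cong e\otimes\xi$ and $f\ast f\cong e\otimes\xi^2$ in $\DG$. Taking stalks at $1$ gives $\xi^2=\xi$. Thus $\xi=1$ and $f\cong e$ in $\DG$. \qed

\section{Idempotents and induction}\label{s:ind}
The next two subsections adapt arguments of \cite[\S\S4,\,5,\,7]{BD} and \cite[\S\S4,\,5,\,8]{De1} to a group which need not be affine.

\subsection{Pairs satisfying the Mackey condition}
\begin{prop}\label{mackey}
Let $(H,\cL)$ be a pair with normalizer $G'$ which satisfies the Mackey condition. Put $e=e_\cL$ and $f=f_\cL$, and let $I$ be the restriction of $\ind_{G'}^G$ to $e\DGp$.
\begin{itemize}
\item[(i)] $J(N)=e\ast N$ defines a braided monoidal functor $J:\DG\to e\DGp$.
\item[(ii)] $JI\cong\id$ and $IJ\cong f\ast(\cdot)$. In particular, $e\ast N\neq0$ if and only if $f\ast N\neq0$.
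\item[(iii)] $f$ is a nonzero idempotent. If $e$ is minimal in $\DGp$, then $f$ is minimal in $\DG$.
\item[(iv)] If $f$ is locally closed, then $I:e\DGp\to f\DG$ is a braided monoidal equivalence.
\end{itemize}
\end{prop}
\begin{proof}
(i) The Mackey condition says that $e\ast\delta_g\ast e=0$ for $g\notin G'$. By base change, $e\ast N'\ast e=0$ for every $N'\in\D(G)$ with $N'|_{G'}=0$. Hence, for $N\in\DG$, the complex $e\ast N\cong e\ast N\ast e\cong e\ast(N|_{G'})\ast e$ is supported on $G'$.

Since $e$ is closed, $N\to JN$ is the universal arrow from $N$ to an object of $e\D_{G'}(G)$. Since $e$ is supported on $G'$, it commutes naturally with all objects of $\D_{G'}(G)$. So the arrow $N_1\ast N_2\to JN_1\ast JN_2$ becomes invertible after convolution with $e$, and it induces the monoidal structure $J(N_1\ast N_2)\cong JN_1\ast JN_2$. This arrow factors as
\[
N_1\ast N_2\to(N_1|_{G'})\ast(N_2|_{G'})\to JN_1\ast JN_2.
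\]
The first map respects the braidings because they are defined by the same change of variables on $G$ and on $G'$. The second respects them by naturality.

(ii) The isomorphism $IJ\cong f\ast(\cdot)$ is \eqref{proj}. For $M\in e\DGp$, restriction to the base point of $G/G'$ gives a morphism $IM\to M$ in $\D_{G'}(G)$. Up to a shift, its cone is the integral of ${}^gM$ over the complement of that point. For $g\notin G'$ we have $e\ast{}^gM\cong e\ast{}^ge\ast{}^gM=0$. Hence $JIM\cong e\ast M\cong M$.

(iii) By (ii), $f\ast IM\cong IJIM\cong IM$. So $f=Ie$ is an idempotent and $I$ takes values in $f\DG$. Also $Jf\cong e\neq0$. Suppose that $e$ is minimal and let $f'\in\DG$ be an idempotent. Then $Jf'$ is $0$ or $e$ by (i), so $f\ast f'\cong IJf'$ is $0$ or $f$.

(iv) Here $f$ is the unit of $f\DG$. So by (ii), $I$ is quasi-inverse to the braided monoidal functor $J|_{f\DG}$.
\end{proof}

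\subsection{The geometric reduction process}
A normal pair $(C,\N)$ always satisfies the Mackey condition. We use the following two facts.

\begin{prop}\label{inputs}
Let $(C,\N)$ be a normal pair for $G$.
\begin{itemize}
\item[(i)] The idempotent $f_\N$ is locally closed in $\DG$.
\item[(ii)] Let $C_1\supset C$ be a connected unipotent subgroup such that $[C_1,C_1]\subset C$ and $\N([x,y])$ is trivial on $C_1\times C_1$. If $(C,\N)$ is compatible with $M\in\D(G)$, then so is some pair $(C_1,\N_1)\geq(C,\N)$.
\end{itemize}
\end{prop}
\begin{proof}
(i) By \cite[Prop.~4.5]{De1}, if an affine group $K$ acts on $C$ by automorphisms and $K'$ is the stabilizer of $\N$, then $\av_{K/K'}(e_\N)$ is a locally closed idempotent in $\D_K(C)$. Take for $K$ the quotient of $G$ by the centre of $G^\circ$, which is affine by Rosenlicht's theorem \cite{R}. The triangulated monoidal functor $\D_K(C)\to\D_G(C)\to\DG$ takes $\av_{K/K'}(e_\N)$ to $f_\N$.

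(ii) For unipotent $G$ this is \cite[Cor.~4.9]{BD}. In general, choose a coset $C_1g$ on which $e_\N\ast M$ is nonzero, and apply that result to the complex $M(xg)$ on $C_1$.
\end{proof}

\begin{prop}\label{reduction}
Let $M\in\DG$ and let $(C,\N)$ be a normal pair compatible with $M$. Then there is an admissible pair $(H,\cL)\geq(C,\N)$ which is compatible with $M$ and for which $f_\cL$ is locally closed.
\end{prop}
\begin{proof}
We use noetherian induction on $G$. We may assume that $(C,\N)$ is maximal among the normal pairs compatible with $M$. Let $G_1$ be its normalizer.

Suppose that $G_1=G$. Then $f_\N=e_\N$ is closed, and we show that $(C,\N)$ is admissible. Let $U=\Ru(G)$ and let $Z/C$ be the neutral component of the centre of $U/C$. The local system $\N([u,z])$ defines a $G$-equivariant homomorphism $\phi:U/C\to(Z/C)^*$ (see \cite[Appendix A.13]{B}). Let $C_1/C$ be the neutral component of $\ker\phi\cap Z/C$. Then $C_1$ is normal in $G$ and satisfies the hypotheses of Proposition \ref{inputs}(ii), so $C_1=C$ by maximality. A nontrivial connected normal subgroup of a connected unipotent group meets the centre in positive dimension. Hence $\ker\phi$ is finite. It follows that $\dim U/C\leq\dim Z/C$, so $Z=U$ and $\phi$ is an isogeny.

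Suppose now that $G_1\neq G$. By Proposition \ref{mackey}(i), $M_1=e_\N\ast M$ lies in $\D_{G_1}(G_1)$. By induction there is an admissible pair $(H,\cL)\geq(C,\N)$ for $G_1$, compatible with $M_1$, whose idempotent $f_1\in\D_{G_1}(G_1)$ is locally closed. It is compatible with $M$, since $e_\cL\ast M\cong e_\cL\ast M_1$. For $g\notin G_1$, the local systems $\cL$ and ${}^g\cL$ differ on $C\subset(H\cap{}^gH)^\circ$. So the normalizer of $(H,\cL)$ in $G$ lies in $G_1$, and the pair is admissible for $G$.

By \eqref{proj} we have $e_\N\ast f_1\cong f_1$, so $f_1$ is a locally closed idempotent in $e_\N\D_{G_1}(G_1)$. By Propositions \ref{inputs}(i) and \ref{mackey}(iv), $\ind_{G_1}^G$ identifies this triangulated monoidal category with $f_\N\DG$. Thus $f_\cL\cong\ind_{G_1}^Gf_1$ is locally closed in $f_\N\DG$, and hence in $\DG$ by \S\ref{s:idem}.
\end{proof}

\subsection{Proofs of Theorems \ref{main2} and \ref{main3}}
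\begin{proof}[Proof of Theorem \ref{main2}]
Part (ii) of Conjecture \ref{conj} follows from Theorem \ref{main1}, applied to $G'$, and Proposition \ref{mackey}(iii).

Let $f$ be a minimal idempotent. Apply Proposition \ref{reduction} to $f$ and the trivial pair. We get an admissible pair $(H,\cL)$ with $f_\cL$ locally closed and $e_\cL\ast f\neq0$. Then $f_\cL\ast f\neq0$ by Proposition \ref{mackey}(ii). Both idempotents are minimal, so $f\cong f_\cL\ast f\cong f_\cL$. This proves (iii), and it shows that every minimal idempotent is locally closed. By (ii) this applies to the idempotent of every admissible pair. Part (i) now follows from Proposition \ref{mackey}(iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
(i) Write $e_i=e_{\cL_i}$ and $f_i=f_{\cL_i}$ for the two pairs. By minimality, $f_1\cong f_2$ if and only if $f_1\ast f_2\neq0$. By Proposition \ref{mackey}(ii), this is equivalent to $e_1\ast f_2\neq0$. If $e_1\ast{}^ge_2=0$ for all $g\in G$, then $e_1\ast f_2=0$ by base change. Conversely, $f_2\ast e_2\cong e_2$, and conjugating gives $f_2\ast{}^ge_2\cong{}^ge_2$. So $e_1\ast f_2=0$ implies $e_1\ast{}^ge_2=0$ for all $g$.

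(ii), (iii) Let $M\neq0$. By Proposition \ref{reduction} there is an admissible pair with $e_\cL\ast M\neq0$, and then $f_\cL\ast M\neq0$. If $M$ were nilpotent, then by Proposition \ref{mackey}(i) the object $e_\cL\ast M$ would be a nonzero nilpotent in $e_\cL\DGp$. This contradicts Theorem \ref{main1}.
\end{proof}

\begin{rk}
The reduction of the theory of character sheaves to the Heisenberg case in \cite[\S9]{De1} was conditional on Conjecture \ref{conj}, and it is now unconditional. We do not address the definition of character sheaves inside $e_\cL\DGp$ for general $G'$.
\end{rk}

\appendix
\section{Appendix: Forgetting supports in the Fourier--Deligne transform}
The following is a known property of the Fourier--Deligne transform; see \cite{S} for the transform on commutative unipotent groups. We derive the form with parameters used in Lemma \ref{lempi} from the case of the affine line.

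\begin{prop}\label{fourier}
Let $\Lambda$ be a connected commutative unipotent group, $Q$ a variety and $K\in\D(Q\times\Lambda^*)$. Then $K(w,\xi)\otimes\sU_\Lambda(\xi,v)$ is clean for the projection $Q\times\Lambda^*\times\Lambda\to Q\times\Lambda$.
\end{prop}
\begin{proof}
For $\Lambda=\mathbb G_a$ we have $\Lambda^*=\mathbb G_a$, and $\sU_\Lambda$ is the pullback of an Artin--Schreier sheaf along $(\xi,v)\mapsto\xi v$. The assertion is then \cite[Thm.~1.3.1.1]{La} for the trivial line bundle on $Q$.

If $\dim\Lambda>1$, choose an exact sequence $0\to\Lambda_1\to\Lambda\to\Lambda_2\to0$ of nontrivial connected groups. Its dual is $0\to\Lambda_2^*\to\Lambda^*\to\Lambda_1^*\to0$. Choose sections $a:\Lambda_2\to\Lambda$ and $b:\Lambda_1^*\to\Lambda^*$ of varieties. Then
\[
\sU_\Lambda\bigl(\xi_2+b(\xi_1),\,v_1+a(v_2)\bigr)\cong\sU_{\Lambda_2}(\xi_2,v_2)\otimes\sU_\Lambda(b(\xi_1),a(v_2))\otimes\sU_{\Lambda_1}(\xi_1,v_1).
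\]
The last two factors do not involve $\xi_2$. So, by induction on the dimension, our complex is clean for the projection which forgets $\xi_2$. Its pushforward has the form $K'(w,v_2,\xi_1)\otimes\sU_{\Lambda_1}(\xi_1,v_1)$. By induction again, with parameter space $Q\times\Lambda_2$, this is clean for the projection which forgets $\xi_1$.
\end{proof}

\end{document}
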